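# Reflexive Hilbert–Schmidt spaces and Grothendieck's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** A Banach space is a Hilbert–Schmidt space if every operator from it into a Hilbert space is $2$-summing. We show that an infinite dimensional Hilbert–Schmidt space can be reflexive, and that Grothendieck's conjecture on tensor products fails among reflexive spaces. There is an infinite dimensional separable reflexive space $X$ for which the injective and projective norms are equivalent on $X\otimes X$. Both $X$ and $X^*$ have cotype $2$ and satisfy Grothendieck's theorem, and every bounded operator from $X$ into $X^*$ is nuclear. The same construction gives a reflexive space with a Schauder basis which satisfies Grothendieck's theorem.

## 0. Introduction

Every operator from a $C(K)$ space or an $L_1$ space into a Hilbert space is $2$-summing [G]. The disc algebra [B] and the quotients of $L_1$ by reflexive subspaces [K], [Pi1] share this property. Following Jarchow [Ja], call $X$ a *Hilbert–Schmidt space* if there is a constant $C$ such that $\pi_2(T)\le C\|T\|$ for all $T:X\to\ell_2$. Arias, Figiel, Johnson and Schechtman [AFJS] studied the case $C=1$ and showed that it forces $X$ to be finite dimensional.

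We ask what an arbitrary $C$ forces. An infinite dimensional Hilbert–Schmidt space cannot contain the spaces $\ell_2^n$ uniformly complemented. Hence it contains the spaces $\ell_1^n$ uniformly [Pi3] and is not superreflexive. None of the examples above is even reflexive.

The question matters because of tensor products. Grothendieck [G] conjectured that the injective and projective norms on $X\otimes Y$ are inequivalent whenever $X$ and $Y$ are infinite dimensional. Pisier [Pi4], [Pi5] refuted this with a space $P$ for which they are equivalent on $P\otimes P$. Both $P$ and $P^*$ have cotype $2$ and satisfy Grothendieck's theorem, meaning that all their operators into $\ell_2$ are $1$-summing. In particular $P$ is a Hilbert–Schmidt space. John [Jo] later proved that every compact operator from $P$ into $P^*$ is nuclear.

Pisier's space is an increasing union of amalgamated $\ell_1$-sums, and his work left open whether a counterexample can be reflexive. To our knowledge this has remained open, and no infinite dimensional reflexive space was known to satisfy Grothendieck's theorem, or even to be a Hilbert–Schmidt space.

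Our main result, Theorem 4.1, gives a reflexive space with all the properties of $P$ just listed. Such a space necessarily fails the approximation property. Theorem 4.3 shows that this failure is not needed for Grothendieck's theorem, which holds in a reflexive space with a basis. By contrast, an infinite dimensional space with an unconditional basis which satisfies Grothendieck's theorem is isomorphic to $\ell_1$ [LP].

Section 1 contains background and two lemmas on Hilbertian subspaces of $L_1$. The new tool is in section 2. A path in a quotient space can be lifted, without knowledge of its future, so that the diameters of all its subpaths are preserved up to an absolute constant (Lemma 2.1). We apply this to reflexive spaces $Z$ built on trees, and find that operators from Hilbert spaces into $Z$ have bounded $4$-variation along the levels of the tree.

In section 3 the branches of the tree are made to code these operators themselves. We then pass to a quotient $X$ of $Z$ in which the operators extend to $L_1$. Reflexivity is automatic, and the lifting lemma shows that $X$ is infinite dimensional and has cotype $2$. Section 4 gives the two examples, and section 5 has some complements.

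Several ideas are borrowed. Forcing extensions by a quotient is Kislyakov's device, as used in [Pi4] and [BP]. Deducing the equivalence of the tensor norms from Kashin decompositions and cotype $2$ is Pisier's strategy. The spaces $Z$ descend from the James tree [J]. Variation norms are used for block estimates in [OS] and are studied for their cotype in [PX], and tree spaces mapping onto a given reflexive space appear in [AR]. The nearest relative of Lemma 2.1 known to us is the theorem of Freeman and Gartland [FG] that Lipschitz-free spaces over quasiconformal trees are isomorphic to $L_1$ spaces.

## 1. Preliminaries.

Scalars are real; complex scalars are treated in section 5. We follow [DJT] and [Pi5] for standard language. The injective and projective tensor norms are $\|\cdot\|_\vee$ and $\|\cdot\|_\wedge$. The Euclidean norm is $|\cdot|$, and $(e_i)$ is the unit vector basis of $\ell_2$. An operator on $\ell_2^d$ is also regarded as an operator on $\ell_2$ which vanishes on $e_i$ for $i>d$.

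Recall that for $T:X\to\ell_2$, the norm $\pi_2(T)$ is the supremum of the Hilbert–Schmidt norms $\|Tu\|_{HS}$ over contractions $u:\ell_2^n\to X$. We use the following known results.

**(A)** (Kashin [Ka]) There is a constant $K_0$ such that $L_2$ of the uniform probability on $2^n$ points is the orthogonal sum of two subspaces on each of which $\|f\|_2\le K_0\|f\|_1$.

**(B)** (Burkholder [Bu]) If $f=\sum f_i$ is a finite sum of martingale differences and $S=(\sum f_i^2)^{1/2}$, then $\lambda\,\mathbb P(S\ge\lambda)\le3\|f\|_1$ for $\lambda>0$.

**(C)** (Maurey; Maurey and Pisier; see [DJT, Chapters 11 and 12]) Every $2$-summing operator on a space of cotype $2$ is $1$-summing. In the definition of cotype $2$, the signs may be replaced by independent standard Gaussian variables $g_i$.

**(D)** (Pisier [Pi2], [Pi5, Theorem 4.1]) If $E^*$ and $F$ have cotype $2$, there is a constant $C$ such that every finite rank operator $T:E\to F$ factors through a Hilbert space as $T=AB$ with $\|A\|\|B\|\le C\|T\|$. The Hilbert space may be taken finite dimensional.

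Give $\Omega_d=\{-1,1\}^d$ and $\Omega=\{-1,1\}^{\mathbb N}$ their uniform probabilities. Functions on $\Omega_d$ are regarded as functions on $\Omega$, and $\mathbb E_d$ is the conditional expectation onto them. For a scalar function $h$ put $\hat h=(\mathbb E\,\omega_ih(\omega))_i$, so that $|\hat h|\le\|h\|_2$. By Khintchine's inequality and duality,

$$\text{every } z\in\ell_2^m \text{ equals } \hat g \text{ for some } g \text{ on } \Omega_m \text{ with } \|g\|_\infty\le2|z|. \tag{1.1}$$

Say that $y:\Omega_m\to X^*$ *represents* $\Phi:X\to\ell_2^m$ if the $i$-th coordinate of $\Phi$ is $\mathbb E\,\varepsilon_iy(\varepsilon)$ for each $i$. Then $|\Phi x|^2\le\mathbb E|y(\varepsilon)x|^2$, and therefore

$$\pi_2(\Phi)\le\max_\varepsilon\|y(\varepsilon)\|. \tag{1.2}$$

Let $H$ be a linear space of functions on $\Omega$, each depending on finitely many coordinates. Call $H$ *$K$-admissible* if it contains the coordinate functions, is invariant under every $\mathbb E_d$, and satisfies $\|h\|_2\le K\|h\|_1$ for $h\in H$. We give $H$ the $L_2$ norm and write $H_d=\mathbb E_dH$. The span $\operatorname{Rad}$ of the coordinate functions is $2$-admissible.

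The first lemma is a variant of Krivine's infinite dimensional version of Kashin's theorem [Kr].

**Lemma 1.1.** *There are a constant $K$ and $K$-admissible spaces $H^1,H^2$ such that, for every $d$, the orthogonal complements of $H^1_d$ and $H^2_d$ in $L_2(\Omega_d)$ are orthogonal to each other.*

**Proof:** Suppose that $f=\sum f_i\neq0$ is a sum of martingale differences with $\|f_i\|_2\le L\|f_i\|_1$. Its square function satisfies $\|S\|_2=\|f\|_2$ and
$$\|S\|_1\ge\Big(\sum\|f_i\|_1^2\Big)^{1/2}\ge\|f\|_2/L .$$
By the Paley–Zygmund inequality, $S\ge\|f\|_2/(2L)$ with probability at least $1/(4L^2)$. So (B) gives $\|f\|_2\le24L^3\|f\|_1$.

By (A), each space $\omega_iL_2(\Omega_{i-1})$ has a Kashin decomposition $F_i^1\oplus F_i^2$. Put $G_d^\iota=F_1^\iota\oplus\dots\oplus F_d^\iota$ and
$$H^\iota=\mathbb R1\oplus\bigoplus_{i\ge1}\omega_i\big(\mathbb R1\oplus G_{i-1}^\iota\big),\qquad\iota=1,2 .$$
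Apply the first paragraph to $\mathbb R1\oplus G_d^\iota$, and then to $H^\iota$. This shows that $H^\iota$ is admissible. The two orthogonal complements are $\bigoplus_{i\le d}\omega_iG^2_{i-1}$ and $\bigoplus_{i\le d}\omega_iG^1_{i-1}$. ∎

Put $N_m=\{g\in L_\infty(\Omega_m):\hat g=0\}$. The second lemma is a form of the theorem of Kislyakov [K] and Pisier [Pi1]. We include a direct proof.

**Lemma 1.2.** *Let $H$ be $K$-admissible, let $E=\mathbb R$ or $E=N_m$, and put $K_1=K+2K(1+K)^2$. For every operator $r:H_d\to E$ there is $g:\Omega_d\to E$ with $\max\|g\|\le K_1\|r\|$ and $rh=\mathbb E\,hg$ for all $h\in H_d$.*

**Proof:** For $E=\mathbb R$, the Hahn–Banach theorem gives the result with constant $K$.

For $E=N_m$, consider functions of $(\omega,\varepsilon)\in\Omega_d\times\Omega_m$. Hats are taken in $\varepsilon$, and $\Pi$ is the orthogonal projection onto $H_d$, acting in $\omega$.

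**Claim:** *If $b:\Omega_d\to\ell_2^m$ satisfies $\max|b|\le1$ and $\Pi b=0$, then there is a function $\kappa(\omega,\varepsilon)$ with $\Pi\kappa=0$, $\hat\kappa=b$ and $\|\kappa\|_\infty\le2(1+K)^2$.*

Assume the claim, and let $\|r\|=1$. The scalar case, applied for each $\varepsilon$, gives $g_0$ bounded by $K$ with $(rh)(\varepsilon)=\mathbb E_\omega h(\omega)g_0(\omega,\varepsilon)$. The function $b=\hat g_0$ is bounded by $K$, and $\Pi b=0$ because $r$ takes values in $N_m$. Take $\kappa$ for this $b$ and put $g=g_0-\kappa$.

**Proof of claim:** Let $\kappa_0$ be the truncation of $\langle b(\omega),\varepsilon\rangle$ to $[-s,s]$, where $s=1+K$, and put $e=\langle b,\varepsilon\rangle-\kappa_0$. We have $(|x|-s)_+\le x^2/(4s)$ and $\mathbb E_\varepsilon\langle b,\varepsilon\rangle^4\le3$. Hence $\|e(\omega,\cdot)\|_2\le1/(2s)$ for every $\omega$.

Let $a(\varepsilon)=\Pi\kappa_0(\cdot,\varepsilon)=-\Pi e(\cdot,\varepsilon)$. Then $\|a(\varepsilon)\|_2\le s$ and $\mathbb E\|a(\varepsilon)\|_2^2\le1/(4s^2)$. By the scalar case there is $\kappa_1$ with $\Pi\kappa_1(\cdot,\varepsilon)=a(\varepsilon)$ and $|\kappa_1(\omega,\varepsilon)|\le K\|a(\varepsilon)\|_2$.

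The function $\kappa'=\kappa_0-\kappa_1$ satisfies $\Pi\kappa'=0$ and $\|\kappa'\|_\infty\le(1+K)^2$. Moreover
$$|b(\omega)-\widehat{\kappa'}(\omega)|\le\|e(\omega,\cdot)\|_2+\|\kappa_1(\omega,\cdot)\|_2\le\frac{1+K}{2s}=\frac12 .$$
Since $\Pi(b-\widehat{\kappa'})=0$, we can repeat the argument on the remainder and sum a geometric series. ∎

## 2. General results.

A *forest* is a set $T$ divided into finite levels $T_0,T_1,\dots$, in which each node has at most one parent, lying in the preceding level. A *segment* is a nonempty finite sequence of nodes, each the parent of the next. The levels met by a segment $\sigma$ form an interval $I(\sigma)$. For a vector valued function $\Phi$ on $T$ we write $\Phi(\sigma)=\sum_{t\in\sigma}\Phi(t)$.

**Lemma 2.1.** *Let $q:E\to F$ be a linear map between normed spaces. Let $E_t$, $t\in T$, be finite dimensional subspaces of $E$ which increase along segments. Assume that every $z\in q(E_t)$ has a preimage in $E_t$ of norm at most $\lambda\|z\|$. If $\Phi(t)\in q(E_t)$ for all $t$, then there are $\Psi(t)\in E_t$ with $q\Psi(t)=\Phi(t)$ such that, for every segment $\sigma$,*
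$$\|\Psi(\sigma)\|\le96\lambda\max\{\|\Phi(\sigma')\|:\sigma'\text{ is a subsegment of }\sigma\}. \tag{2.1}$$

**Proof:** Rescaling the norm of $E$, we may take $\lambda=1$. By a diagonal argument we may assume that $T$ is finite. Rescaling $\Phi$, we may then assume that all its nonzero values have norm at least $1$.

Walk along a branch from its root. At the node $t$, cut $\Phi(t)$ into $\lceil\|\Phi(t)\|\rceil$ equal steps, with no steps if $\Phi(t)=0$. This produces vectors $z_1,z_2,\dots$ of norm at most $1$. For an interval $J$ of integers, let $\operatorname{osc}J$ be the maximum of $\|\sum_{n\in J'}z_n\|$ over subintervals $J'\subset J$. We shall choose $x_n$ with $qx_n=z_n$ such that
$$\Big\|\sum_{n\in J}x_n\Big\|\le96\operatorname{osc}J\qquad\text{whenever }\operatorname{osc}J\ge1. \tag{2.2}$$
The choice of $x_n$ will be made in the current space $E_t$ and will depend only on the branch up to $t$. Thus the same choices can be used on all branches through $t$.

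This suffices. Let $\Psi(t)$ be the sum of the $x_n$ belonging to $t$. Subdividing the edges of a polygonal path does not change its diameter. So if $J$ consists of the steps belonging to $\sigma$, then $\operatorname{osc}J$ is the maximum in (2.1), and this is at least $1$ unless $J$ is empty.

*Cells.* A $0$-cell is a single step, and it closes as soon as that step is taken. For $m\ge1$, an $m$-cell is a union of consecutive $(m-1)$-cells. It closes the first time that one of its $(m-1)$-cells closes while its own oscillation exceeds $2^m$. The next $m$-cell then begins.

*The procedure.* Put $c_m=2^{m+2}$. For each $m\ge0$ we keep an integer counter $p_m\in[0,c_m]$ and a vector $a_m$, all initially zero. Set $p_{-1}=0$. We maintain
$$\|a_m\|\le p_m-p_{m-1}\qquad(m\ge0). \tag{2.3}$$
For $m\ge1$ we also maintain that $qa_m$ is the sum of the $z_n$ over the closed $(m-1)$-cells of the current $m$-cell. In particular $\|qa_m\|\le2^m$ at the start of each step. Step $n$ has three parts.

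(i) Choose $b_n$ with $qb_n=z_n$ and $\|b_n\|\le1$, and set $a_0=b_n$. Let $m(n)$ be the least $m\ge1$ with $p_m=c_m$, or $\infty$ if there is none. Increase $p_j$ by one for $0\le j<m(n)$. Then (2.3) persists, except possibly for $m=m(n)$.

(ii) If (2.3) still holds, put $k_n=0$. Otherwise let $m=m(n)$ and $L=p_m-p_{m-1}$. Then $L<\|a_m\|\le L+1$ and $L\ge c_m-c_{m-1}=2^{m+1}$. Choose $a'$ with $qa'=qa_m$ and $\|a'\|\le2^m\le\|a_m\|/2$, and put
$$k_n=\frac{a'-a_m}{\|a_m\|-\|a'\|}.$$
Then $qk_n=0$ and $\|k_n\|\le3$. The denominator is at least $1$, so convexity gives $\|a_m+k_n\|\le\|a_m\|-1\le L$. Replace $a_m$ by $a_m+k_n$, which restores (2.3). In either case set $x_n=b_n+k_n$.

(iii) For $m=0,1,\dots$ in turn, as long as the current $m$-cell closes at step $n$, add $a_m$ to $a_{m+1}$ and reset $a_m$ and $p_m$ to zero. When this is done $p_{m-1}$ is already zero, so (2.3) is preserved.

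*The estimate.* Consider the initial part of an $m$-cell which ends at step $n$. After part (ii) of that step, $a_0+\dots+a_m$ is the sum of all the $b_j$ in this initial part and of those $k_j$ in it for which $m(j)\le m$. By (2.3) its norm is at most $p_m\le c_m$. Every step with $m(j)>m$ increases $p_m$, so the cell has at most $c_m$ such steps. Hence the sum of the $x_j$ over any initial part of an $m$-cell has norm at most $c_m+3c_m=4c_m$.

Now let $\operatorname{osc}J\ge1$, and take the least $m\ge1$ with $\operatorname{osc}J\le2^m$. Then $J$ contains no closed $m$-cell, so it meets at most two $m$-cells. The sum over $J$ is therefore a signed sum of at most three initial sums. Its norm is at most $12c_m=48\cdot2^m\le96\operatorname{osc}J$. ∎

A *weight* on $T$ is a strictly positive function $\rho$ on segments such that $\sum_j\rho(\sigma_j)^4\le\rho(\sigma)^4$ whenever the $\sigma_j$ are disjoint subsegments of $\sigma$. Call a finite family of segments *separated* if the intervals $I(\sigma_j)$ are disjoint. For a function $\Phi$ from $T$ into a normed space put
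$$|||\Phi|||=\sup\Big\{\Big(\sum_j\frac{\|\Phi(\sigma_j)\|^4}{\rho(\sigma_j)^4}\Big)^{1/4}:(\sigma_j)\text{ separated}\Big\}.$$
Since $\rho$ is monotone, the lifting in Lemma 2.1 satisfies
$$|||\Psi|||\le96\lambda\,|||\Phi|||. \tag{2.4}$$

Let $Z_k$ be the space of scalar functions on $T_k$. Let $P_I$ denote restriction to the levels in an interval $I$, and write $P_k=P_{\{k\}}$. Define
$$\mathcal K=\Big\{\sum_jc_j\frac{1_{\sigma_j}}{\rho(\sigma_j)}:(\sigma_j)\text{ separated},\ \sum_j|c_j|^{4/3}\le1\Big\}.$$
Then $P_I\mathcal K\subset\mathcal K$, and $P_{[0,k]}\mathcal K$ is a compact symmetric set spanning $Z_{\le k}=Z_0\oplus\dots\oplus Z_k$. So the gauge of $\operatorname{conv}\mathcal K$ is a norm on the finitely supported functions. Let $Z=Z(T,\rho)$ be the completion.

The spaces $Z_k$ form a finite dimensional decomposition of $Z$ with $\|P_I\|\le1$. The norm on $Z_{\le k}$ depends only on the forest and the weight up to level $k$. We identify an operator $\Phi$ on $Z$ with the function $t\mapsto\Phi(1_t)$. By Hölder's inequality, the norm of $Z^*$ is $|||\cdot|||$.

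**Proposition 2.2.** *Let $(I_j)$ range over finite families of disjoint finite intervals.*

(a) *For $x\in Z$, $\sum_j\|P_{I_j}x\|^4\le\|x\|^4$.*

(b) *For an operator $\Phi$ on $Z$, $|||\Phi|||^4=\sup\sum_j\|\Phi P_{I_j}\|^4$.*

(c) *If $x_j=P_{I_j}x_j$, then $\|\sum x_j\|\le(\sum\|x_j\|^{4/3})^{3/4}$.*

(d) *If $\Phi=(y_1,\dots,y_m):Z\to\ell_2^m$, then $|||\Phi|||\le(\sum\|y_i\|^2)^{1/2}$.*

(e) *$Z$ is reflexive.*

**Proof:** It is enough to prove (a) for $x=\sum_ic_i1_{\sigma_i}/\rho(\sigma_i)$ in $\mathcal K$. Let $\sigma_{ij}$ be the part of $\sigma_i$ with levels in $I_j$, and put $\beta_{ij}=\rho(\sigma_{ij})/\rho(\sigma_i)$, with $\rho(\emptyset)=0$. Then
$$\|P_{I_j}x\|\le\Big(\sum_i|c_i\beta_{ij}|^{4/3}\Big)^{3/4}\quad\text{and}\quad\sum_j\beta_{ij}^4\le1 .$$
Minkowski's inequality gives (a).

In (b), the inequality $\le$ holds because $\|1_\sigma\|\le\rho(\sigma)$. Conversely, Hölder's inequality on $P_I\mathcal K$ bounds $\|\Phi P_I\|^4$ by $\sum_i\|\Phi(\sigma_i)\|^4/\rho(\sigma_i)^4$ for some separated family with levels in $I$. The union of such families for the intervals $I_j$ is again separated.

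For $y\in Z^*$, (b) says that $\sum\|yP_{I_j}\|^4\le\|y\|^4$. This gives (c) by duality and shows that the decomposition is shrinking. By (a) it is boundedly complete, so (e) follows. Part (d) is Minkowski's inequality. ∎

For $u:\ell_2^n\to Z$ define the *variation*
$$V(u)=\sup_{(I_j)}\Big(\sum_j\|P_{I_j}u\|^4\Big)^{1/4}.$$
The next result extends (a) from vectors to operators. It is the reason for our choice of exponents.

**Proposition 2.3.** *For every $u:\ell_2^n\to Z$ we have $V(u)\le192\|u\|$.*

**Proof:** Let $\Phi:Z\to\ell_2^m$. Apply Lemma 2.1 to the map $g\mapsto\hat g$ on $L_\infty(\Omega_m)$. By (1.1) and (2.4),
$$\text{there is }\Psi:T\to L_\infty(\Omega_m)\text{ with }\widehat{\Psi(t)}=\Phi(t)\text{ and }|||\Psi|||\le192|||\Phi|||. \tag{2.5}$$
The functionals $y(\varepsilon)=\Psi(\cdot)(\varepsilon)$ represent $\Phi$, so $\pi_2(\Phi)\le192|||\Phi|||$.

Given disjoint $I_1,\dots,I_m$, put $\alpha_j=\|P_{I_j}u\|$. Choose $y_j=y_jP_{I_j}$ in the unit ball of $Z^*$ with $|u^*y_j|=\alpha_j$, and let $\Phi=(\alpha_jy_j)_{j\le m}$. For any interval $J$, Hölder's inequality and Proposition 2.2(a) give
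$$|\Phi P_Jx|\le\Big(\sum_j\alpha_j^2\|y_jP_J\|^2\|P_{I_j}x\|^2\Big)^{1/2}\le\Big(\sum_j\alpha_j^4\|y_jP_J\|^4\Big)^{1/4}\|x\| .$$
By Proposition 2.2(b), applied to $\Phi$ and to each $y_j$, we get $|||\Phi|||^4\le\sum\alpha_j^4$. Therefore
$$\Big(\sum\alpha_j^4\Big)^{1/2}=\|\Phi u\|_{HS}\le192\Big(\sum\alpha_j^4\Big)^{1/4}\|u\| .$$
∎

## 3. The construction.

Fix finitely many $K$-admissible spaces $H^\iota$. With $K_1$ as in Lemma 1.2, put $M=96K_1$ and $\theta=1/(8M)$. We define two weighted forests $S$ and $T$ by induction on the levels, and put $Z=Z(T,\rho)$.

Let $S_0$ be empty. Let $T_0$ be a single node of weight $1$, which will have no children. Suppose that the levels below $k$ have been defined, so that $Z_{\le k-1}$ has its norm. Put $d_k=2\dim Z_{\le k-1}$, and choose a finite nonempty set $\mathcal N_k$ of nonzero operators from $\ell_2^{d_k}$ into $Z_{k-1}$. In this section the choice is arbitrary. Set
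$$S_k=\{(\iota,u_1,\dots,u_k):u_i\in\mathcal N_i\},\qquad T_k=S_k\times\Omega_{d_k}.$$
The nodes of level $1$ are roots. For $k\ge2$, the parent of a node is obtained by deleting $u_k$ and, in $T$, keeping only the first $d_{k-1}$ signs.

If $\sigma$ is a segment of $S$ or $T$ whose last node carries the operators $u_1,\dots,u_k$, define
$$\rho(\sigma)=V\Big(\sum_{i\in I(\sigma)}u_i\Big).$$
This uses only the norm of $Z_{\le k-1}$. The definition of $V$ shows that $\rho$ is a weight. Note that $d_k\ge2k$.

Let $W$ be the closed span in $Z$ of the vectors
$$\mathbb E_\omega\,h(\omega)1_{(s,\omega)}-\theta\,u_k\hat h,\qquad s=(\iota,u_1,\dots,u_k)\in S,\quad h\in H^\iota_{d_k}. \tag{3.1}$$
Put $X=Z/W$, with quotient map $Q$. Then $X$ is separable and reflexive, and $X^*=W^\perp$. The relations (3.1) are designed for the following purpose.

**Proposition 3.1.** *Let $u:\ell_2^{d_l}\to Z_{\le l-1}$ satisfy $V(u)\le1$. Assume that for $1\le k\le l$, the operator $P_{k-1}u$ is a convex combination of members of $\mathcal N_k$ lying within distance $2^{-k}$ of it. Then for each $\iota$ there is $\varphi:\Omega_{d_l}\to X$ with*
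$$\max\|\varphi\|\le2/\theta\qquad\text{and}\qquad\mathbb E\,h\varphi=Qu\hat h\quad(h\in H^\iota_{d_l}).$$

**Proof:** Choose random $u_k\in\mathcal N_k$ with mean $P_{k-1}u$ and $\|u_k-P_{k-1}u\|\le2^{-k}$. Then $V(\sum u_k)\le2$. For $\omega\in\Omega_{d_l}$, let $\sigma_\omega$ be the segment of $T$ running from level $1$ to the node $((\iota,u_1,\dots,u_l),\omega)$. We have $\|1_{\sigma_\omega}\|\le\rho(\sigma_\omega)\le2$. Applying (3.1) at level $k$ to $\mathbb E_{d_k}h$ and summing over $k$, we get
$$\mathbb E_\omega\,h(\omega)Q1_{\sigma_\omega}=\theta\,Q\sum_ku_k\hat h .$$
Let $\varphi(\omega)$ be the mean of $\theta^{-1}Q1_{\sigma_\omega}$ over the random choices. ∎

We next show that the quotient has enough functionals.

**Proposition 3.2.** *The space $X$ is infinite dimensional. Put $C_1=192(1+4M)$. Every operator $\Phi:X\to\ell_2^m$ is represented by a function $y:\Omega_m\to X^*$ with $\max\|y\|\le C_1|||\Phi Q|||$. In particular $\pi_2(\Phi)\le C_1|||\Phi Q|||$.*

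**Proof:** Let $E$ be a finite dimensional normed space. Let $\mathcal A(E)$ be the Banach space of all $\Psi:T\to E$ with $|||\Psi|||<\infty$.

Let $\mathcal B(E)$ consist of the functions $r$ with $|||r|||<\infty$ which assign to each $s=(\iota,u_1,\dots,u_k)\in S$ an operator $r(s):H^\iota\to E$ satisfying $r(s)=r(s)\mathbb E_{d_k}$. Here $|||r|||$ is computed on $S$ using operator norms. This makes sense because $\iota$ is constant along segments.

Define $R,U:\mathcal A(E)\to\mathcal B(E)$ by
$$(R\Psi)(s)h=\mathbb E_\omega\,h(\omega)\Psi(s,\omega),\qquad(U\Psi)(s)h=\Psi(u_k\hat h).$$
Thus $\Psi$ vanishes on $W$ exactly when $(R-\theta U)\Psi=0$.

Both maps are contractions. Indeed, let $\sigma$ be a segment of $S$. Each choice of signs $\omega$ determines a segment $\sigma_\omega$ of $T$ with the same levels and weight, and $(R\Psi)(\sigma)h=\mathbb E\,h(\omega)\Psi(\sigma_\omega)$. Hence $\|(R\Psi)(\sigma)\|\le\max_\omega\|\Psi(\sigma_\omega)\|$, which gives $\|R\|\le1$. Also
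$$\|(U\Psi)(\sigma)\|\le\|\Psi P_{I(\sigma)-1}\|\,\Big\|\sum_{i\in I(\sigma)}u_i\Big\|\le\|\Psi P_{I(\sigma)-1}\|\,\rho(\sigma),$$
so $\|U\|\le1$ by Proposition 2.2(b).

**Claim:** *If $E=\mathbb R$ or $E=N_m$, then every $r\in\mathcal B(E)$ equals $(R-\theta U)\Psi$ for some $\Psi\in\mathcal A(E)$ with $|||\Psi|||\le2M|||r|||$.*

To prove the claim, apply Lemma 2.1 to the part of $S$ with a fixed $\iota$. At a node of level $k$, use the space of functions $g:\Omega_{d_k}\to E$ with the supremum norm. Let $qg$ be the operator $h\mapsto\mathbb E\,hg$ on $H^\iota$. By Lemma 1.2, the hypotheses of Lemma 2.1 hold with $\lambda=K_1$. Doing this for every $\iota$, we obtain $\Psi_1\in\mathcal A(E)$ with $R\Psi_1=r$ and $|||\Psi_1|||\le M|||r|||$.

In the same way, solve $R\Psi_{j+1}=\theta U\Psi_j$ with $|||\Psi_{j+1}|||\le\frac18|||\Psi_j|||$. Then $\Psi=\sum\Psi_j$ proves the claim.

Now let $\Phi:X\to\ell_2^m$. By (2.5), $\Phi Q$ has a lifting $\Psi_0\in\mathcal A(L_\infty(\Omega_m))$ with $|||\Psi_0|||\le192|||\Phi Q|||$. Put $r=(R-\theta U)\Psi_0$. Since $(R-\theta U)(\Phi Q)=0$, every $r(s)$ takes its values in $N_m$.

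The claim gives $\Psi\in\mathcal A(N_m)$ with $(R-\theta U)\Psi=r$ and $|||\Psi|||\le4M|||\Psi_0|||$. Then $\Psi_0-\Psi$ is still a lifting of $\Phi Q$, and it vanishes on $W$. Take $y(\varepsilon)=(\Psi_0-\Psi)(\cdot)(\varepsilon)$.

It remains to see that $X$ is infinite dimensional. For large $k$, $H^\iota_{d_k}$ is a proper subspace of $L_2(\Omega_{d_k})$, because $\|h\|_2\le K\|h\|_1$ on it. So there is a norm one $y_k\in Z^*$, supported on level $k$, with $Ry_k=0$. By the claim there is $y_k'$ with $(R-\theta U)y_k'=\theta Uy_k$ and $\|y_k'\|\le2M\theta=\frac14$. The functionals $y_k+y_k'$ form a bounded sequence in $W^\perp$, and their mutual distances are at least $\frac12$. ∎

The proof of (b) below is a dual form of the argument for Maurey's extension theorem.

**Corollary 3.3.** (a) *$X$ has cotype $2$.*

(b) *Every $u:\ell_2^n\to X$ equals $Q\tilde u$ for some $\tilde u:\ell_2^n\to Z$ with $V(\tilde u)\le192C_1\|u\|$.*

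**Proof:** For (a), given $x_1,\dots,x_m$, choose $y_i\in X^*$ with $\|y_i\|=\|x_i\|$ and $y_i(x_i)=\|x_i\|^2$. Represent $(y_1,\dots,y_m)$ by $y$ as in Proposition 3.2. By Proposition 2.2(d),
$$\sum\|x_i\|^2=\mathbb E\,y(\varepsilon)\Big(\sum\varepsilon_ix_i\Big)\le C_1\Big(\sum\|x_i\|^2\Big)^{1/2}\mathbb E\Big\|\sum\varepsilon_ix_i\Big\| .$$

For (b), let $u_0$ be any linear lifting of $u$. By Proposition 2.3 it is enough to show that the distance from $u_0$ to $L(\ell_2^n,W)$ is at most $C_1\|u\|$. The distance is attained, by reflexivity.

Let $f$ be a functional on $L(\ell_2^n,Z)$ of norm less than $1$ which annihilates $L(\ell_2^n,W)$. The dual of $L(\ell_2^n,Z)$ is $\ell_2^n\otimes Z^*$ with the projective norm. So we can write $f(v)=\operatorname{tr}(B\Gamma v)$, where
$$\Gamma=(y_1,\dots,y_m):Z\to\ell_2^m,\quad\sum\|y_i\|^2\le1,\qquad B:\ell_2^m\to\ell_2^n,\quad\|B\|_{HS}\le1 .$$
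The assumption on $f$ says that $B\Gamma$ vanishes on $W$.

Let $\Pi$ be the orthogonal projection onto $(\Gamma W)^\perp$. Then $B=B\Pi$, and $\Pi\Gamma=\Phi Q$ for some $\Phi:X\to\ell_2^m$. Moreover $|||\Phi Q|||\le|||\Gamma|||\le1$. Hence
$$|f(u_0)|=|\operatorname{tr}(B\Phi u)|\le\|\Phi u\|_{HS}\le C_1\|u\|,$$
and the Hahn–Banach theorem finishes the proof. ∎

## 4. The examples.

We now make two choices of the data $H^\iota$ and $\mathcal N_k$. The first gives the main result.

**Theorem 4.1.** *There is an infinite dimensional separable reflexive Banach space $X$ with the following properties.*

(a) *The injective and projective norms are equivalent on $X\otimes X$.*

(b) *Both $X$ and $X^*$ have cotype $2$, and every operator from either of them into $\ell_2$ is $1$-summing.*

(c) *Every bounded operator from $X$ into $X^*$ is nuclear.*

**Proof:** Use the spaces $H^1,H^2$ of Lemma 1.1. Choose $\mathcal N_k$ so that every contraction from $\ell_2^{d_k}$ into $Z_{k-1}$ is a convex combination of members of $\mathcal N_k$ within distance $2^{-k}$ of it. A finite part of a fine grid, translated so as to miss $0$, will do. Let $X$ be the resulting space. It is infinite dimensional, separable, reflexive and of cotype $2$. We reduce the rest to the following lemma.

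**Lemma 4.2.** *There is a constant $C$ such that for all $n$, all $u,v:\ell_2^n\to X$ and all $y_1,\dots,y_n\in X^*$,*
$$\Big\|\sum_iue_i\otimes ve_i\Big\|_\wedge\le C\|u\|\|v\|, \tag{4.1}$$
$$\pi_2(u^*)\le C\|u\|, \tag{4.2}$$
$$\sum_iy_i(ue_i)\le C\|u\|\;\mathbb E\Big\|\sum_ig_iy_i\Big\| . \tag{4.3}$$

**Reduction to Lemma 4.2:** A tensor $z\in X\otimes X$ is a finite rank operator from $X^*$ into $X$, of norm $\|z\|_\vee$. Since $X^{**}=X$ has cotype $2$, (D) lets us write $z=\sum ue_i\otimes ve_i$ with $\|u\|\|v\|\le C'\|z\|_\vee$, where $C'$ does not depend on $z$. So (4.1) gives (a).

Given $y_i\in X^*$, choose $u$ with $\|ue_i\|=\|y_i\|$ and $y_i(ue_i)=\|y_i\|^2$. Then $\|u\|\le(\sum\|y_i\|^2)^{1/2}$, so (4.3) and (C) show that $X^*$ has cotype $2$.

Every operator from $X^*$ into $\ell_2^n$ has the form $u^*$, so (4.2) says that $X^*$ is a Hilbert–Schmidt space. So is $X$, because for $A:X\to\ell_2$,
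$$\|Au\|_{HS}=\|u^*A^*\|_{HS}\le C\|u\|\|A\| .$$
Now (C) gives (b).

By (a), every bounded bilinear form on $X\times X$ is integral. Thus every operator from $X$ into $X^*$ is integral. Integral operators into a reflexive space are nuclear [DU, Chapters VI and VIII], which gives (c).

**Proof of Lemma 4.2:** By Corollary 3.3(b) and homogeneity, we may suppose that $u=Q\tilde u$ and $v=Q\tilde v$ with $V(\tilde u),V(\tilde v)\le1$. It is then enough to prove the three estimates with $\|u\|$ and $\|v\|$ replaced by $1$.

For fixed $n$, the left sides are continuous in $u$ and $v$, and the projections $P_{[0,l-1]}$ do not increase $V$. So we may assume that $\tilde u$ and $\tilde v$ take values in $Z_{\le l-1}$, where $d=d_l\ge n$.

Let $F_k\subset\ell_2^n$ be the sum of the ranges of $(P_{[0,k-1]}\tilde u)^*$ and $(P_{[0,k-1]}\tilde v)^*$. These subspaces increase, and $\dim F_k\le d_k$. The assertions are invariant under an orthogonal change of basis in $\ell_2^n$, made simultaneously for $u$, $v$ and $(y_i)$. We may therefore assume that each $F_k$ is spanned by the first $\dim F_k$ basis vectors.

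Then $P_{k-1}\tilde u$ and $P_{k-1}\tilde v$ are contractions from $\ell_2^{d_k}$ into $Z_{k-1}$, and Proposition 3.1 applies. Use it for $\tilde u$ with $\iota=1$ and for $\tilde v$ with $\iota=2$. We get $\varphi,\psi:\Omega_d\to X$, bounded by $2/\theta$, of the form
$$\varphi(\omega)=\sum_i\omega_i\,ue_i+\varphi'(\omega),\qquad\psi(\omega)=\sum_i\omega_i\,ve_i+\psi'(\omega),$$
where $\varphi'\in(H_d^1)^\perp\otimes X$ and $\psi'\in(H_d^2)^\perp\otimes X$.

By Lemma 1.1, the spaces $\operatorname{Rad}_d$, $(H_d^1)^\perp$ and $(H_d^2)^\perp$ are mutually orthogonal. Hence, in the algebraic tensor product,
$$\sum_iue_i\otimes ve_i=\mathbb E\,\varphi(\omega)\otimes\psi(\omega).$$
The right side has projective norm at most $4/\theta^2$, which proves (4.1). The function $\varphi$ represents $u^*$, so (1.2) gives (4.2). Finally,
$$\sum y_i(ue_i)=\mathbb E\Big(\sum\omega_iy_i\Big)(\varphi(\omega))\le\frac2\theta\,\mathbb E\Big\|\sum\omega_iy_i\Big\|\le\frac2\theta\sqrt{\frac\pi2}\;\mathbb E\Big\|\sum g_iy_i\Big\| .$$
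This proves the lemma and the theorem. ∎

For the second example we impose fewer relations.

**Theorem 4.3.** *There is an infinite dimensional reflexive space $Y$ of cotype $2$ with a Schauder basis such that every operator from $Y$ into $\ell_2$ is $1$-summing.*

**Proof:** Use the single admissible space $\operatorname{Rad}$. Choose finite sets $\mathcal G_k\subset Z_{k-1}\setminus\{0\}$ so that every point of the unit ball of $Z_{k-1}$ is a convex combination of points of $\mathcal G_k$ within distance $2^{-k}$ of it. Let $\mathcal N_k$ consist of the operators $\xi\mapsto\xi_jz$ with $j\le d_k$ and $z\in\mathcal G_k$. By section 3, $Y=Z/W$ is infinite dimensional, reflexive and of cotype $2$.

*Operators into $\ell_2$.* Let $\Phi:Y\to\ell_2^m$ be a contraction. Take intervals $I_1<\dots<I_n$, unit vectors $x_j=P_{I_j}x_j$ in $Z$, and scalars with $\sum\alpha_j^4=1$. Define $ue_j=\alpha_jx_j$. By Proposition 2.2(c) and Hölder's inequality, for every interval $J$,
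$$\|P_Ju\|^4\le\sum_j\alpha_j^4\|P_Jx_j\|^4 .$$
So $V(u)\le1$ by Proposition 2.2(a).

Each $P_{k-1}u$ has the form $\xi\mapsto\xi_jz$ with $j\le k$ and $\|z\|\le1$. Proposition 3.1 therefore gives $\varphi$, bounded by $2/\theta$, with $\mathbb E\,\omega_j\varphi=\alpha_jQx_j$. By Bessel's inequality,
$$\sum\alpha_j^2|\Phi Qx_j|^2\le\mathbb E|\Phi\varphi|^2\le4/\theta^2 .$$
Taking the supremum over the $\alpha_j$, the $x_j$ and the intervals, we get $|||\Phi Q|||\le2/\theta$ from Proposition 2.2(b). By Proposition 3.2, $\pi_2(\Phi)\le2C_1/\theta$. So $Y$ is a Hilbert–Schmidt space, and by (C) its operators into $\ell_2$ are $1$-summing.

*A finite dimensional decomposition.* The unit ball of $Z_k$ is the absolutely convex hull of the vectors $1_t/\rho(\{t\})$, $t\in T_k$. For $k\ge1$, define $D:Z_k\to Z_{k-1}$ by $D1_{(s,\omega)}=\theta u_k\omega$, where $u_k$ is the last operator in $s$. Our choice of $\mathcal N_k$ gives $\|u_k\omega\|=\|u_k\|=\rho(\{(s,\omega)\})$. Thus $\|D\|\le\theta$ on each $Z_k$.

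Let $R_k$ be the span of the vectors $\mathbb E\,\omega_i1_{(s,\omega)}$ with $s\in S_k$ and $i\le d_k$. The relations (3.1) of level $k$ span $\{x-Dx:x\in R_k\}$. Put
$$\Lambda_k=P_{[0,k]}+\sum_{l>k}D^{l-k}P_l .$$
This is a projection onto $Z_{\le k}$ of norm at most $2$, and $\Lambda_k\Lambda_l=\Lambda_{\min(k,l)}$. It fixes the relations of level at most $k$ and annihilates the others. Hence the $\Lambda_k$ induce a finite dimensional decomposition of $Y$.

Moreover, $QZ_{\le k}$ is naturally $2$-isomorphic to $Z_{\le k}/\Lambda_kW$. So for $k\ge1$ the $k$-th block of the decomposition is isomorphic, uniformly in $k$, to
$$Z_{\le k}/(\Lambda_kW+Z_{\le k-1})=Z_k/R_k .$$

*A basis.* The space $Z_k/R_k$ is an $\ell_1$-sum of copies of $L_1(\Omega_{d_k})/\operatorname{Rad}_{d_k}$. The conditional expectations induce a monotone decomposition of the latter space. Its first block is one dimensional, and the others are $2$-isomorphic to the spaces $L_1(\Omega_i)/\mathbb R1$. These in turn are uniformly isomorphic to $\ell_1^{2^i-1}$. Thus the blocks of $Y$ have bases with uniformly bounded constants, and their concatenation is a basis of $Y$. ∎

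## 5. Appendix.

We close with some complements. The first shows that the exponents $4/3$ and $4$ leave no room.

**Proposition 5.1.** *Let $X$ be an infinite dimensional Hilbert–Schmidt space with a finite dimensional decomposition satisfying an upper $p$-estimate and a lower $q$-estimate on blocks, where $p\le2\le q$. Then $\frac1p-\frac1q\ge\frac12$.*

**Proof:** Take unit vectors $x_1,\dots,x_n$ from distinct summands, with uniformly bounded biorthogonal functionals $y_j$ supported on the same summands. Define $ue_j=x_j$ and $\Phi=(y_1,\dots,y_n)$. Up to constants independent of $n$, we have $\|u\|\le n^{1/p-1/2}$ and $\|\Phi\|\le n^{1/2-1/q}$. On the other hand, $\|\Phi u\|_{HS}=\sqrt n$. ∎

**Remarks.** 1. Theorems 4.1 and 4.3 hold for complex scalars as well. All the properties involved pass to complexifications, by splitting tensors and operators into real and imaginary parts.

2. The space $X$ of Theorem 4.1 fails the approximation property. Otherwise, being reflexive, it would have the metric approximation property, and (D) would make it isomorphic to a Hilbert space.

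3. Pisier [Pi4] embeds every space of cotype $2$ into one of his counterexamples. There is no reflexive version of this, even for $\ell_2$. Indeed, $2$-summing operators on a reflexive space are compact, so every operator between $\ell_2$ and a reflexive Hilbert–Schmidt space, in either direction, is compact.

4. Property (b) in Theorem 4.1 does not imply property (a). The reflexive space $X\oplus X^*$ satisfies (b). It is isomorphic to its own dual, so it fails (c), and hence also (a).
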